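\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\new\newcommand{\OO}{\mathbb O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sC}{\mathcal C}
\newcommand{\sI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\fie}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OGr}{OGr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\lev}{lev}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{exa}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof }}
\newcommand{\QED}{\ifhmode\unskip\nobreak\fi\quad\ensuremath{\mathrm{QED}}\par\medskip}

\title{Ninefolds in $\PP^{13}$ -- \\ Hartshorne's bound fails for local
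complete intersections in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over an algebraically closed field of any characteristic $p>0$, we
construct a normal, arithmetically Gorenstein ninefold $X\subset\PP^{13}$
that is a local complete intersection but not a complete intersection. Its
ideal has a $9\times16$ resolution, and at least seven equations are
needed to define $X$ even as a set. Thus the extension of Hartshorne's
conjecture to local complete intersection varieties is false in every
positive characteristic, and so is its set theoretic version. The examples
are nonsingular in codimension~2, but they are not smooth.
\end{abstract}

The subject of this paper is a family of codimension~4 subvarieties
$X\subset\PP^{13}$ that are cut out locally by four equations and globally
by nine. Since $9>\frac23\cdot13$, they lie in the range where
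Hartshorne's conjecture predicts only complete intersections. Each is the
inverse image of the affine cone $\Si$ over the spinor tenfold, viewed as
a subvariety of codimension~4 in a quadric cone $Q\subset\aff^{16}$ of
rank~16.

Two facts make this work. The ideal of $\Si$ in $Q$ has a {\em finite}
free resolution, although $Q$ is singular (see \ref{s!res}). And in
characteristic $p$, Frobenius provides a finite graded map
$\aff^{14}\to Q$ (see \ref{s!exa}). The inverse image under this map is
nonreduced; we obtain a normal variety by composing the map with a
general unipotent isometry of $Q$ having polynomial entries.

Our varieties always have singular points (see \ref{s!sing}). We make no
claim about the conjecture for nonsingular varieties, or about
characteristic~0.

\section{Introduction} \label{s!1}

We work over an algebraically closed field $k$. A subscheme of $\PP^n$ of
pure codimension $c$ is a {\em complete intersection} if its homogeneous
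ideal has $c$ generators, and a {\em local complete intersection} (lci) if
its ideal sheaf has $c$ generators near each point. It is a {\em set
theoretic complete intersection} if its support is the intersection of $c$
hypersurfaces.

\subsection{Background and Hartshorne's conjecture}

Hartshorne \cite{H} conjectured in 1974 that a nonsingular variety
$X\subset\PP^n$ with $\dim X>\frac23n$ is a complete intersection. The
Grassmannian $\Gr(2,5)\subset\PP^9$ and the spinor tenfold
$\OGr(5,10)\subset\PP^{15}$ show that the inequality must be strict. The
conjecture holds in any characteristic if the degree is small compared to
the dimension; see Erman, Sam and Snowden \cite{ESS}, and the recent work
of Fedorov \cite{Fe}. Ionescu and Russo \cite{IR} proved it for complex
varieties cut out by quadrics.

A good part of the evidence does not use nonsingularity. Ogus' version of
the Barth theorems \cite{O} and the criteria of Faltings \cite{Fa} and Ran
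\cite{Ra} apply to local complete intersections. This leads to the lci
form of the conjecture:
\begin{quote}
$(*)$\quad {\em An lci subvariety $X\subset\PP^n$ with $\dim X>\frac23n$
is a complete intersection.}
\end{quote}
Cones show that some local assumption is necessary. We have found no
counterexample to $(*)$ in the literature, in any characteristic.

For arithmetically Gorenstein $X$ of codimension~3, statement $(*)$
follows from the structure theorem of Buchsbaum and Eisenbud \cite{BE2}:
if the ideal is not a complete intersection, the submaximal Pfaffians
define a non-lci locus of codimension $\le10$ in $\PP^n$. Huneke and
Ulrich \cite{HU} proved similar bounds for all ideals in the linkage class
of a complete intersection. Thus codimension~4 is the first case in which
a Gorenstein counterexample can occur, and there $(*)$ asks for $n\ge13$.

\subsection{Main aim}

We show that $(*)$ fails in this first case, in every positive
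characteristic. The failure is topological: the third Chern class of the
normal bundle is not a multiple of $h^3$, where $h$ is the hyperplane
class. For this reason no other scheme structure on $X$ is a complete
intersection either.

Several ingredients have a history. The description of $\OGr(5,10)$ by
octonions is classical, as is the fact that it lies on nonsingular
quadrics. Its weighted forms are studied by Corti and Reid \cite{CR}, and
Dias \cite{D} obtains ideals of codimension~4 from its equations. For the
method of pulling back a key variety, see for example Coughlan and Ducat
\cite{CD}. To resolve our ideal we use the technique of Reid
\cite[2.5--2.6]{Re}: a matrix with isotropic image determines a self-dual
complex of length~4, which is exact by \cite{BE1} if it degenerates only
in codimension $\ge4$. The use of Frobenius to map projective space to a
quadric is due to Tango \cite{T} in characteristic~2. The device of
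factoring a Frobenius power of a quadratic form, which works for all $p$,
comes from the constructions of vector bundles on $\PP^4$ and $\PP^5$ by
Mohan Kumar \cite{K} and Kumar, Peterson and Rao \cite{KPR}.

\subsection{Contents of the paper}

Section~\ref{s!2} writes out the nine equations and their resolution,
gives explicit nonreduced examples, and defines the ninefolds $X_\tau$.
The Main Theorem is stated in \ref{s!main}, and its first two parts are
proved in \ref{s!pf}. Section~\ref{s!3} studies the conormal bundle and
proves the third part, on set theoretic equations. Section~\ref{s!4}
explains the limits of the construction and lists some open problems.

\section{The main result} \label{s!2}

The characteristic of $k$ plays no role until \ref{s!exa}.

\subsection{The nine equations} \label{s!eq}

Write elements of the split octonion algebra $\OO$ as Zorn matrices
\[
a=\begin{pmatrix} a_0 & u \\ v & a_4 \end{pmatrix}, \qquad
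b=\begin{pmatrix} b_3 & y \\ x & b_1 \end{pmatrix},
\]
where $u,v,x,y$ are 3-vectors and the diagonal entries are scalars. The
product is
\begin{equation}
ab=\begin{pmatrix}
a_0b_3+u\cdot x & a_0y+b_1u-v\times x \\
b_3v+a_4x+u\times y & a_4b_1+v\cdot y
\end{pmatrix}.
\label{eq!ab}
\end{equation}
The norm is $N(a)=a_0a_4-u\cdot v$, and the conjugate $\bar a$ is obtained
by swapping $a_0,a_4$ and changing the signs of $u,v$. The polar form
$\pr ab=N(a+b)-N(a)-N(b)$ is a perfect pairing. We use the following
standard identities \cite[Chapter~1]{SV}. They are polynomial identities
with integer coefficients, so they hold over any commutative ring.
\begin{gather}
N(ab)=N(a)N(b), \qquad \overline{ab}=\bar b\bar a, \qquad
\bar a(ab)=N(a)b=(ba)\bar a, \label{eq!id1} \\
\pr{ab}c=\pr b{\bar ac}=\pr a{c\bar b}, \label{eq!id2} \\
a(\bar bc)+b(\bar ac)=\pr ab\,c=(c\bar a)b+(c\bar b)a. \label{eq!id3}
\end{gather}

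Give $V=\OO\oplus\OO=\aff^{16}$ the nondegenerate quadratic form
\begin{equation}
\fie(a,b)=N(a)-N(b)=a_0a_4-\psi, \quad\hbox{where}\quad
\psi=u\cdot v+b_1b_3-x\cdot y.
\label{eq!fie}
\end{equation}
We also write $\pr\cdot\cdot$ for the polar form of $\fie$. Let
$Q\subset V$ be the cone $\fie=0$, and let $\Si\subset Q$ be the subscheme
defined by the nine entries of
\[
L=\bigl(N(a),\,ab\bigr).
\]
In $V$, it is defined by the ten equations $N(a)=N(b)=0$, $ab=0$. This is
the cone over $\OGr(5,10)$, but we do not need that identification.

\begin{lem} \label{lem!Si}
$\Si\setminus0$ is smooth and irreducible of dimension~$11$. It is locally
cut out in $Q\setminus0$ by four equations.
\end{lem}

\pf The variety $C=\{a\ne0,\ N(a)=0\}\subset\OO$ is smooth and irreducible
of dimension~7. Let $a\in C$ and choose $e$ with $\pr{\bar a}e=1$. If
$ab=0$ then \eqref{eq!id3} gives $b=\bar a(\bar eb)$. Therefore the kernel
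of $b\mapsto ab$ is $\bar a\OO$, and $\dim a\OO+\dim\bar a\OO=8$. Since
$N$ vanishes on both subspaces, each has dimension~4.

Thus $ab=0$ defines a rank~4 vector bundle over $C$, on which $N(b)$
vanishes. This bundle is $\Si\cap\{a\ne0\}$. The symmetry
$(a,b)\mapsto(\bar b,\bar a)$ gives the same description of
$\Si\cap\{b\ne0\}$, and the two open sets meet. The last statement follows
because $Q\setminus0$ is smooth of dimension~15. \QED

Assign a {\em level} to each coordinate, and to the corresponding basis
vector of $V$, as follows:
\[
\begin{array}{c|ccccc}
\hbox{level} & 0 & 1 & 2 & 3 & 4 \\ \hline
\hbox{coordinates} & a_0 & b_1,\,x & u,\,v & b_3,\,y & a_4
\end{array}
\]
This gives $V=V_0\oplus\dots\oplus V_4$, with summands of dimension
$1,4,6,4,1$. We write $V_{\ge j}=\bigoplus_{i\ge j}V_i$. The forms
$N(a)$, $N(b)$ and $\fie$ are homogeneous of level~4, so $V_j$ is dual to
$V_{4-j}$. The top row of \eqref{eq!ab} has level~3, and the bottom row
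has level~5.

\subsection{The free resolution} \label{s!res}

Let $R$ be a Noetherian ring and $a,b\in\OO_R$ two octonions over $R$ with
$N(a)=N(b)$. Set $F=R\oplus\OO_R$, so that $L\in F$, and define
\[
M\colon F\to V_R \quad\hbox{by}\quad M(t,c)=(\bar ac-tb,\ c\bar b-ta).
\]
Then $M(L)=0$ by \eqref{eq!id1}. Moreover, \eqref{eq!id1} and
\eqref{eq!id2} give
\[
\fie\bigl(M(t,c)\bigr)=\bigl(N(a)-N(b)\bigr)\bigl(N(c)-t^2\bigr)=0,
\]
so the image of $M$ is totally isotropic. Identifying $V_R$ with its dual,
we get a complex of free modules of ranks $1,9,16,9,1$:
\begin{equation}
R \xleftarrow{\ L^\vee} F^\vee \xleftarrow{\ M^\vee} V_R
\xleftarrow{\ M\ } F \xleftarrow{\ L\ } R \leftarrow 0.
\label{eq!cx}
\end{equation}

\begin{lem} \label{lem!res}
If the ideal $I\subset R$ generated by the entries of $L$ has grade
$\ge4$, then \eqref{eq!cx} is a free resolution of $R/I$.
\end{lem}

\pf We first claim that if $R$ is a field and $L\ne0$, then $L$ spans
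$\ker M$. Suppose that $\bar ac=tb$ and $c\bar b=ta$. Multiplying the
first equation on the left by $a$ gives $N(a)c=t\,ab$. If $N(a)\ne0$ this
proves the claim.

Otherwise $ab\ne0$, so $t=0$. Then $\bar ac=0$, and conjugating
$c\bar b=0$ gives $b\bar c=0$. Choose $e$ with $\pr{ab}e=1$, that is,
$\pr a{e\bar b}=1$. The two identities in \eqref{eq!id3} give
\[
c=a\bigl((b\bar e)c\bigr)+(e\bar b)(\bar ac)=a\bigl((b\bar e)c\bigr)
\quad\hbox{and}\quad (b\bar e)c=\pr ec\,b.
\]
Hence $c=\pr ec\,ab$, which proves the claim.

It follows that for general $R$, the maps in \eqref{eq!cx} have ranks
$1,8,8,1$ over the residue field of every prime outside $V(I)$. So the
ideals of minors of these sizes have radical containing $I$, and therefore
have grade $\ge4$. The exactness criterion of \cite{BE1} (see also
\cite[Section~1.4]{BH}) says that a finite free complex is a resolution if
for each $i$ the minors of the expected size of its $i$th map generate an
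ideal of grade $\ge i$. \QED

From now on $S=k[t_1,\dots,t_{14}]$ is the coordinate ring of $\PP^{13}$.
Call a vector $\la=(a,b)\in V\otimes S$ {\em admissible} if
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item there are integers $d_0>0$ and $\delta\ge0$ such that its
coordinates of level $j$ are forms of degree $d_0+j\delta$;
\item $\fie(\la)=0$;
\item its coordinates have no common zero in $\PP^{13}$.
\end{enumerate}
By (i) and (iii), the morphism $\la\colon\aff^{14}\to Q$ is finite. The
entries of $L(\la)$ are homogeneous. Write $I(\la)\subset S$ for the ideal
they generate, and $X(\la)\subset\PP^{13}$ for the subscheme it defines.

\begin{prop} \label{prop!X}
Let $\la$ be admissible, and suppose that $\dim X(\la)\le9$. Then
$S/I(\la)$ is Gorenstein of codimension~$4$, with Betti numbers
$1,9,16,9,1$. The scheme $X(\la)$ is a connected lci of pure
dimension~$9$, and is not a complete intersection.
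\end{prop}

\pf The ideal $I=I(\la)$ is proper, and has grade $\ge4$ by assumption. So
\eqref{eq!cx} resolves $S/I$. The resolution is minimal at the origin,
where all entries of $L$ and $M$ vanish. Since grade is at most projective
dimension, $I$ is perfect of grade~4. The last Betti number is~1, so $S/I$
is Gorenstein.

In particular $S/I$ has depth~10. Hence $I$ is saturated, and $X(\la)$ is
connected of pure dimension~9. It is not a complete intersection, because
$I$ needs nine generators. On each chart $t_i=1$ it is the inverse image
of $\Si$ under a morphism to $Q\setminus0$, so it is locally defined by
four equations by Lemma~\ref{lem!Si}. \QED

\subsection{Simple examples} \label{s!exa}

Assume that $k$ has characteristic $p>0$.

\begin{exa} \label{exa!Frob} \rm
Let $q>1$ be a power of $p$, and set
\[
m_j=4+j(q-2), \quad\hbox{so that}\quad m_j+m_{4-j}=4q.
\]
Number the coordinates of levels $1,2,3$ from 1 to 14. Put
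$w_i=t_i^{m_j}$ if the $i$th coordinate has level $j$. With $\psi$ as in
\eqref{eq!fie}, the form $\zeta=\psi(w_1,\dots,w_{14})$ has degree $4q$.
Define
\begin{equation}
\la_0=\bigl(\zeta;\ w_1^q,\dots,w_{14}^q;\ \zeta^{q-1}\bigr),
\label{eq!la0}
\end{equation}
where the first entry is $a_0$ and the last is $a_4$. The coefficients of
$\psi$ lie in the prime field, so
\[
\fie(\la_0)=\zeta^q-\psi(w_1^q,\dots,w_{14}^q)=0.
\]
The entries of level $j$ have degree $qm_j$, and the 14 middle entries
already have no common zero. Thus $\la_0$ is admissible, with $d_0=4q$ and
$\delta=q(q-2)$.

The image of $\la_0$ meets the line $V_4\subset\Si$ only at 0. So it meets
the irreducible 11-fold $\Si$ in a proper closed subset. Since $\la_0$ is
finite, $\dim X(\la_0)\le9$, and Proposition~\ref{prop!X} applies.
\end{exa}

\begin{exa} \rm
If $q=2$, the $m_j$ are all equal, and one can take $w_i=t_i$ instead.
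This gives an lci scheme of dimension~9 in $\PP^{13}$ defined by nine
quartics.
\end{exa}

These schemes are nowhere reduced, because the differential of every entry
of \eqref{eq!la0} is a multiple of $d\zeta$. To obtain a variety we move
$\la_0$, using the fact that $\delta>0$ when $q\ge3$.

\subsection{Definition of the ninefolds $X_\tau$} \label{s!def}

Fix a power $q\ge3$ of $p$, and keep $\la_0$ and $\delta$ as in
Example~\ref{exa!Frob}. For $e,f\in V$, define an endomorphism of $V$ by
\[
\xi_{ef}(z)=\pr ze\,f-\pr zf\,e.
\]
There are 44 unordered pairs of distinct basis vectors $e,f$ with
$\lev e+\lev f>4$. For such a pair, $\xi_{ef}$ raises levels by
$\lev e+\lev f-4$, and the maps $1+s\,\xi_{ef}$ for $s\in k$ form a root
subgroup of $\SO(\fie)$.

These root subgroups generate the unipotent radical $G$ of the stabiliser
of the flag $\{V_{\ge j}\}$. Its Lie algebra $\fg$ is spanned by the
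$\xi_{ef}$. For any fixed order of the factors, the map
\[
g\colon\aff^{44}\to G, \qquad g(\tau)=\prod(1+\tau_{ef}\,\xi_{ef})
\]
is an isomorphism of varieties \cite[14.4]{B}.

Let $T$ be the vector space of 44-tuples $\tau=(\tau_{ef})$ in which
$\tau_{ef}\in S$ is a form of degree $(\lev e+\lev f-4)\delta$. For
$\tau\in T$, set
\[
\la_\tau=g(\tau)\la_0 \quad\hbox{and}\quad X_\tau=X(\la_\tau).
\]
Each factor of $g(\tau)$ preserves conditions (i)--(iii), so $\la_\tau$ is
admissible. Since $G$ preserves $V_4$, we still have, for $t\in\aff^{14}$,
\begin{equation}
\la_\tau(t)\in V_4 \quad\hbox{only if}\quad t=0.
\label{eq!miss}
\end{equation}
The scheme $X_\tau$ is defined by four equations of degree $4q^2-\delta$,
one of degree $4q^2$, and four of degree $4q^2+\delta$.

\subsection{The Main Theorem} \label{s!main}

{\em Let $k$ be an algebraically closed field of characteristic $p>0$, and
$q\ge3$ a power of $p$. For general $\tau\in T$, the subscheme
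$X=X_\tau\subset\PP^{13}$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\rm(\arabic{enumi})}
\item $X$ is an lci of dimension~$9$. It is arithmetically Gorenstein,
with Betti numbers $1,9,16,9,1$, and so is not a complete intersection.

\item $X$ is reduced, irreducible and normal. Its singular locus has
codimension $\ge3$ in $X$.

\item $X$ is not the set theoretic intersection of six or fewer
hypersurfaces.
\end{enumerate}}

\subsection{Proof of (1) and (2)} \label{s!pf}

The point is that away from $V_{\ge2}$, the group $G$ supplies all the
directions normal to $\Si$ in $Q$.

\begin{lem} \label{lem!tr}
If $\si\in\Si$ and $\si\notin V_{\ge2}$, then
$\fg\si+T_\si\Si=T_\si Q$.
\end{lem}

\pf We have $T_\si Q=\si^\perp$. Some coordinate of $\si$ of level $\le1$
is nonzero, so there is a basis vector $e$ of level $\ge3$ with
$\pr\si e\ne0$. For any $f\in V_{\ge2}$ we have $\xi_{ef}\in\fg$. If also
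$f\in\si^\perp$, then $\xi_{ef}(\si)=\pr\si e\,f$. Thus
\[
\fg\si\supset V_{\ge2}\cap\si^\perp.
\]
Since $T_\si\Si\subset\si^\perp$, it is enough to prove that
$V_{\ge2}+T_\si\Si=V$.

The subspace $T_\si\Si$ has codimension~5. So we need five equations of
$\Si$ whose differentials are independent on $V_{\ge2}$. Write
$P=a_0y+b_1u-v\times x$ and $P'=b_3v+a_4x+u\times y$ for the two vector
entries of \eqref{eq!ab}, and use the following table.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l}
\hbox{nonzero at $\si$} & \hbox{five equations} & \hbox{five coordinates}
\\ \hline
a_0 & N(a),\ \ a_0b_3+u\cdot x,\ \ P & a_4,\ b_3,\ y \\
b_1 & N(b),\ \ a_4b_1+v\cdot y,\ \ P & b_3,\ a_4,\ u \\
x_1 & N(b),\ \ a_0b_3+u\cdot x,\ \ P_2,\ P_3,\ P'_1
& y_1,\ u_1,\ v_3,\ v_2,\ a_4
\end{array}
\]
In each row the five coordinates have level $\ge2$. The Jacobian matrix of
the five equations with respect to them is diagonal, with entries $\pm$
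the coordinate in the first column. The cases $x_2\ne0$ and $x_3\ne0$
follow by cyclically permuting the components of the vectors. \QED

Let $\Lambda\subset\PP^{13}$ be the closed set where $\la_0$ takes values
in $V_{\ge2}$. Since $G$ preserves $V_{\ge2}$, every $\la_\tau$ defines
the same set.

\medskip\noindent{\bf Step 1 } {\em For general $\tau$, the scheme
$X_\tau\setminus\Lambda$ is smooth of dimension~$9$ at each of its
points.}

Generic smoothness is not available in characteristic $p$, so we count
conditions on 1-jets. Work on one of the 14 charts $t_i=1$, and fix a
point $t\in\aff^{13}\setminus\Lambda$. On this chart the $\tau_{ef}$ are
arbitrary polynomials of degree bounded by a positive integer. So the
linear map
\[
T\to k^{44}\oplus\mathrm{Hom}(k^{13},k^{44}), \qquad
\tau\mapsto\bigl(\tau(t),d\tau_t\bigr)
\]
is surjective.

By Lemma~\ref{lem!tr}, the map $\aff^{44}\to Q\setminus0$ given by
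$s\mapsto g(s)\la_0(t)$ is transverse to $\Si$. Therefore $t\in X_\tau$
holds only for $\tau(t)$ in a subset of codimension $\ge4$.

Fix such a value $\tau(t)$, and take four local equations of $\Si$ in $Q$
at $\la_\tau(t)$. Their pullbacks define $X_\tau$ near $t$, and have
Jacobian matrix
\[
J_0+J_1\,d\tau_t
\]
at $t$. Here $J_0$ and $J_1$ depend only on $t$ and $\tau(t)$, and $J_1$
is a $4\times44$ matrix of rank~4 by transversality. Thus the Jacobian is
a surjective affine linear function of $d\tau_t$ with values in the
$4\times13$ matrices. Among these, the matrices of rank $<4$ have
codimension~10.

Hence the $\tau\in T$ for which $t$ lies on $X_\tau$ with Jacobian of rank
$<4$ form a subset of codimension $\ge14$. As $t$ moves in a variety of
dimension~13, these subsets sweep out a constructible set of codimension
$\ge1$ in $T$. This proves Step~1.

\medskip\noindent{\bf Step 2 } {\em For every $\tau$, we have
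$\dim(X_\tau\cap\Lambda)\le6$.}

Consider the coordinates $(u,v,b_3,y)$ of $\la_\tau$ on the affine cone
over $\Lambda$. They are forms of positive degree, and by \eqref{eq!miss}
their only common zero is the origin. So they define a finite map from
this cone to $\aff^{10}$. Setting $a_0=b_1=0$ and $x=0$ in the equations
of $\Si$, we see that the cone over $X_\tau\cap\Lambda$ maps into the set
\[
u\cdot v=0, \qquad b_3v+u\times y=0, \qquad v\cdot y=0.
\]
The first equation defines a cone of dimension~5 in the space of $(u,v)$.
The others are linear in the four variables $(b_3,y)$. They have rank
$\ge2$ if $u\ne0$, because $y\mapsto u\times y$ has rank~2. They also have
rank~2 if $u=0$ and $v\ne0$. Over $u=v=0$ the fibre has dimension~4. So
the set has dimension $\le7$, which proves Step~2.

\medskip\noindent{\bf Conclusion } For general $\tau$, the two steps give
$\dim X_\tau\le9$, so Proposition~\ref{prop!X} proves (1). They also show
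that the singular locus has dimension $\le6$. Since $X_\tau$ is
Cohen--Macaulay of pure dimension~9, it is normal by Serre's criterion. It
is connected, and therefore reduced and irreducible. This proves (2). \QED

\section{Properties of the conormal bundle} \label{s!3}

This section proves part (3) of Theorem~\ref{s!main}. Let $X=X_\tau$ be as
in parts (1) and (2), and $\la=\la_\tau$. Write $\sC=\sI_X/\sI_X^2$ for
the conormal bundle and $h$ for the hyperplane class. We show that a Chern
class of a twist of $\sC$ is positive on one effective 4-cycle of $X$ and
zero on another. The Lefschetz theorem forbids this if $X$ has few
equations.

\subsection{Two disjoint subvarieties} \label{s!dis}

Split the coordinates of $V$ into two groups of eight:
\[
A=(a_0,b_3,u,x) \quad\hbox{and}\quad B=(a_4,b_1,v,y).
\]
By \eqref{eq!fie}, the form $\fie$ is a perfect bilinear pairing between
$A$ and $B$. The diagonal entries of \eqref{eq!ab},
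\[
f_A=a_0b_3+u\cdot x \quad\hbox{and}\quad f_B=a_4b_1+v\cdot y,
\]
are nondegenerate quadratic forms in $A$ and in $B$ respectively. The
other eight equations of $\Si\subset V$ are bilinear in $A$ and $B$.

Let $X_A\subset X$ be the closed set where the $A$-coordinates of $\la$
vanish, and define $X_B$ likewise. They are disjoint, because $\la$ has no
zero on $\PP^{13}$. The set $X_A$ is defined in $\PP^{13}$ by the nine
equations $A=f_B=0$, and $X_B$ by $B=f_A=0$. So both are nonempty, of
dimension $\ge4$.

\begin{lem} \label{lem!zero}
Let $d$ be the degree of $f_A(\la)$. The section of $\sC(d)$ defined by
$f_A(\la)$ vanishes exactly on $X_A$, and $X_A$ has pure dimension~$5$.
\end{lem}

\pf On each chart $t_i=1$, the pullback of the conormal bundle of
$\Si\setminus0$ in $Q\setminus0$ maps onto $\sC$. Both have rank~4, so
this is an isomorphism. Therefore our section vanishes at $t$ if and only
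if $df_A=\kappa\,d\fie$ at the point $\la(t)$, for some $\kappa\in k$.

If $\kappa\ne0$, comparing coefficients of $dB$ gives $A=0$. If $\kappa=0$
then $df_A=0$, and again $A=0$. Conversely, $A=0$ implies $df_A=0$. This
proves the first statement.

The set $\Si\cap\{A=0\}$ is the irreducible quadric cone $f_B=0$. It has
dimension~7 and contains $V_4$. By \eqref{eq!miss}, the image of the
finite map $\la$ meets it in a proper closed subset. Hence
$\dim X_A\le5$. On the other hand, every component of the zero locus of a
section of a rank~4 bundle on a ninefold has dimension $\ge5$. \QED

For a 4-cycle $z$ on $X$, set
\[
\gamma(z)=\deg\bigl(c_4(\sC(d))\cap z\bigr).
\]
The zero locus in Lemma~\ref{lem!zero} has the expected dimension. So
$c_4(\sC(d))\cap[X]$ is represented by a positive cycle with support $X_A$
\cite[Proposition~14.1]{Fu}. If $z_1$ is the intersection of $X$ with five
general hyperplanes, it follows that $\gamma(z_1)>0$.

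Now let $z_2$ be any subvariety of $X_B$ of dimension~4. Our section has
no zero on $z_2$, so the top Chern class vanishes there. Thus
\begin{equation}
\gamma(z_1)>0 \quad\hbox{and}\quad \gamma(z_2)=0.
\label{eq!ga}
\end{equation}

\subsection{Proof of (3)}

Suppose that $X$ is the intersection of $r\le6$ hypersurfaces as a set.
Then $U=\PP^{13}\setminus X$ is a union of $r$ affine open sets. We use
\'etale cohomology with coefficients in $\Q_\ell$ for a prime $\ell\ne p$,
and ignore Tate twists.

An affine variety of dimension~13 has no cohomology above degree~13
\cite[VI.7]{M}. By Mayer--Vietoris, $H^j(U)=0$ for $j>12+r$, so in
particular for $j\ge19$. Poincar\'e duality on the smooth variety $U$
gives $H^i_c(U)=0$ for $i\le7$. In the exact sequence
\[
H^i(\PP^{13})\to H^i(X)\to H^{i+1}_c(U),
\]
the first map is therefore surjective for $i\le6$. Hence
$c_j(\sC)=\kappa_jh^j$ in $H^{2j}(X)$ for $j\le3$, with
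$\kappa_j\in\Q_\ell$. For every 4-cycle $z$ on $X$, this gives
\begin{equation}
\deg\bigl(c_j(\sC)\,h^{4-j}\cap z\bigr)=\kappa_j\deg z.
\label{eq!kj}
\end{equation}

Equation \eqref{eq!kj} also holds for $j=4$, with $\kappa_4=\deg X$.
Indeed $c_4(\sC)=c_4(\sC^\vee)$, and the self-intersection formula for the
regular embedding $X\subset\PP^{13}$ \cite[Corollary~6.3]{Fu} identifies
the degree of $c_4(\sC^\vee)\cap z$ with the intersection number
$X\cdot z$ in $\PP^{13}$.

Since $c_4(\sC(d))=\sum_j c_j(\sC)(dh)^{4-j}$, we conclude that
$\gamma(z)=\kappa\deg z$ for a constant $\kappa$ independent of $z$. Both
$z_1$ and $z_2$ have positive degree, so this contradicts \eqref{eq!ga}.
The proof of Theorem~\ref{s!main} is complete. \QED

\section{Final remarks, open problems} \label{s!4}

\subsection{The singular locus} \label{s!sing}

No $X_\tau$ is a smooth ninefold. Let $\Pi\cong\PP^3$ be the subspace on
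which the ten variables $t_i$ of levels 1 and~2 vanish. Then $\zeta=0$ on
$\Pi$, so $\la_\tau$ maps the cone over $\Pi$ to $V_{\ge3}$. The equations
of $\Si$ are quadrics of level $\le5$, so $V_{\ge3}\subset\Si$ and
$\Pi\subset X_\tau$.

At a point of $V_{\ge3}$, the differentials of these quadrics involve only
coordinates of level $\le2$. The corresponding entries of $\la_\tau$ lie
in the ideal generated by $\zeta$ and the ten powers $w_i^q$ that vanish
on $\Pi$. So the Jacobian matrix of $X_\tau$ has rank $\le1$ along $\Pi$.

\subsection{Characteristic zero}

Frobenius enters only in the construction of an admissible vector. In
characteristic~0, let $Q^{14}\subset\PP^{15}$ be the projective quadric
$\fie=0$. A nonconstant morphism $\PP^{13}\to Q^{14}$ would be an
admissible vector with $\delta=0$. By Kleiman's theorem \cite{Kl}, a
general translate of it under $\SO(\fie)$ would be transverse to the
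spinor tenfold. Proposition~\ref{prop!X} would then give a nonsingular
ninefold in $\PP^{13}$ that is not a complete intersection.

Thus Hartshorne's conjecture over $\mathbb C$ implies the following
concrete statement: {\em sixteen forms $f_i,g_i$ of the same positive
degree in $14$ variables that satisfy $\sum_{i=1}^8f_ig_i=0$ have a common
zero in $\PP^{13}$.} The analogous statement for three products in four
variables is false, as shown by the identity
\[
t_1^2t_2^2-t_3^2t_4^2-(t_1t_2+t_3t_4)(t_1t_2-t_3t_4)=0.
\]

\subsection{Open problems}

\begin{itemize}
\item Does an admissible vector exist in characteristic~0?

\item In odd characteristic, is there an admissible vector $\la$ for which
$X(\la)$ is a smooth ninefold? By \ref{s!sing}, it cannot be one of the
$\la_\tau$.

\item Our examples have $\dim X=2c+1$, where $c$ is the codimension. Can
$\dim X-2c$ be arbitrarily large for lci varieties that are not complete
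intersections?

\item The least number of equations defining $X_\tau$ as a set is 7, 8
or~9. Which is it?
\end{itemize}

\end{document}
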